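\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Explicit formulas for the cubic Schr\"odinger and Korteweg--de\,Vries equations, and a spectrally accurate scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove {\it explicit formulas}, of the kind known for the Benjamin--Ono equation, for the focusing and defocusing cubic Schr\"odinger equations with arbitrary $L^2$ data on the torus and on the line, and for the Korteweg--de\,Vries equation with $H^2$ data on the torus. The solution at time $t$ is obtained by solving one {\it linear} equation built from a Lax operator of the initial data. No direct or inverse spectral transform is involved. The key step is to add a space variable and to replace the Riesz--Szeg\H o projector by the Cauchy transform in two dimensions. For the periodic Schr\"odinger equation, we deduce a fully discrete scheme which needs {\it no time stepping} and has {\it spectral accuracy}.
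\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem for the two best known integrable dispersive equations, mainly on the torus $\T=\R/2\pi\Z$. The first one is the cubic nonlinear Schr\"odinger equation
\begin{equation}\label{eq:NLS}\tag{NLS}
i\partial_tu+\partial_x^2u=2\sigma|u|^2u,\qquad u_{|t=0}=u_0,
\end{equation}
which is defocusing for $\sigma=1$ and focusing for $\sigma=-1$. It is globally well-posed in $L^2$, by Bourgain \cite{Bou} on $\T$ and Tsutsumi \cite{Ts} on $\R$.

The second one is the Korteweg--de\,Vries equation
\begin{equation}\label{eq:KdV}\tag{KdV}
\partial_tu+\partial_x^3u=6u\partial_xu,\qquad u_{|t=0}=u_0,
\end{equation}
with $u$ real-valued. We use its global well-posedness in $H^2(\T)$, see \cite{Bou}. The symmetry $u\mapsto c+u(t,x+6ct)$ allows us to assume that $u_0$ has mean zero.
\medskip

For a few nonlocal integrable equations, the solution is given by an {\it explicit formula} in terms of the Lax operator of the initial data. Such formulas were found by G\'erard--Grellier \cite{GG} for the cubic Szeg\H o equation, by G\'erard \cite{G} for the Benjamin--Ono equation (see \cite{GH} for its hierarchy), by Badreddine \cite{Bad} and Killip--Laurens--Vi\c san \cite{KLV} for the Calogero--Sutherland and Calogero--Moser derivative NLS equations, and by G\'erard--Lenzmann \cite{GL} for half-wave maps. For instance, with $D=-i\partial_x$, Badreddine's formula is
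\begin{equation}\label{eq:CS}
u(t,z)=\big\langle (I-ze^{-it(2L_{u_0}+1)}\,\Pi e^{-ix})^{-1}u_0,1\big\rangle,\qquad L_{u_0}f=Df+\sigma u_0\Pi(\overline{u_0}f),
\end{equation}
where $|z|<1$ and $\Pi$ projects onto the Hardy space $L^2_+$ of non-negative frequencies. These formulas have had striking consequences, among them soliton resolution for the Benjamin--Ono equation \cite{GGM1}. Alama Bronsard--Chen--Dolbeault \cite{ACD} turned them into numerical schemes without time stepping, see also \cite{AL}.

All these equations have a Lax pair on a Hardy space, and the usual Lax pairs of \eqref{eq:NLS} and \eqref{eq:KdV} are not of this type. In \cite[Remark 1.3]{ACD}, finding an explicit formula for either of these two equations is called the ``holy grail'' of the subject. Neither appears among the known examples in the recent survey \cite{GGM2}. We give such a formula for both.

Let us first recall how these equations have been solved so far. In the periodic setting, one can use theta functions \cite{IM,MT}, Birkhoff coordinates \cite{KP,GK}, Riemann--Hilbert problems \cite{DFL,BNT}, or Toeplitz operators in the spectral variable \cite{Ko,KKZ,Zh}. Each of these methods first computes spectral data of $u_0$, such as a spectral curve with a divisor, a monodromy matrix or Weyl functions, and then reconstructs the solution from them. In another direction, Quastel--Rodriguez \cite{QR} very recently represented solutions of the Kadomtsev--Petviashvili equation, of which \eqref{eq:KdV} is a reduction, by a path integral over the Airy line ensemble. To our knowledge, no formula like \eqref{eq:CS} was known for \eqref{eq:NLS} or \eqref{eq:KdV}.

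Our starting point is to regard $u$ as a function on the cylinder $\T\times\R$ which does not depend on the second variable $y$. The projector $\Pi$ integrates the Cauchy kernel over the circle. We integrate the same kernel over the whole cylinder, which gives the operator $\cC=(D+\partial_y)^{-1}$. With this change, the Calogero--Sutherland nonlinearity $uD\Pi(|u|^2)$ becomes $uD\cC(|u|^2)=(|u|^2-\|u\|^2)u$, which is that of \eqref{eq:NLS} up to a phase. We show that the Lax pair and its commutation relation with the shift both survive the substitution. Formula \eqref{eq:CS} then holds for \eqref{eq:NLS} in almost the same form.

\begin{rem}[Origin of the ideas]
Conjugating the shift by the propagator of a Lax pair is the method of \cite{GG,G}, and our operators are modelled on those of \cite{Bad,KLV}. The Lax operator $D+qD^{-1}r$ comes from the constrained KP hierarchy \cite{KSS,CL}. The extra variable is suggested by the classical fact that \eqref{eq:NLS} and \eqref{eq:KdV} are reductions of the Davey--Stewartson and Novikov--Veselov equations, see \cite{KS}. Operators such as $x+2tL$ go back to Orlov--Schulman \cite{OS}, and our difference equation \eqref{eq:diff} is a relative of the factorization method of Reyman--Semenov-Tian-Shansky \cite{RS}.
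\end{rem}

\subsection{Results}

We equip $\T$ with the measure $dx/2\pi$, and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\T)$. On the cylinder, we set $Z=x+iy$ and
\[
\cH^r_\pm=e^{\pm y/2}H^r\big(\R_y;L^2(\T)\big),\qquad r\in\{0,-1\}.
\]
Any function in $L^2(\T)$, seen as constant in $y$, belongs to $\cH_-^0+\cH_+^0$. The shift $\Sigma:\cH^r_-\to\cH^r_+$ and the Cauchy transform $\cC:\cH^r_+\to\cH^r_+$ are
\[
\Sigma f=e^{-iZ}f,\qquad \cC f(Z)=\frac1{2\pi}\iint_{\T\times\R}\frac{f(Z')}{1-e^{i(Z-Z')}}\,dx'dy'.
\]
Our Lax operators act on $\cH^r_+$ by
\[
L^{\rm NLS}_{u_0}f=Df+\sigma u_0\,\cC(\overline{u_0}f),\qquad L^{\rm KdV}_{u_0}f=Df+u_0\,\cC f.
\]
The functional $\langle\cdot,1\rangle$ in \eqref{eq:CS} is replaced by its jump across the circle $y=0$,
\begin{equation}\label{eq:jump}
\cJ[f]=\lim_{y\to0^-}\langle f(\cdot,y),1\rangle-\lim_{y\to0^+}\langle f(\cdot,y),1\rangle.
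\end{equation}
To include rough data, we take as the definition of $\cJ$ the spectral form of this jump,
\begin{equation}\label{eq:J}
\cJ[f]=-\lim_{\substack{|\mu|\to\infty\\ \Re\mu=-1/2}}\mu\,\langle\widetilde f(\mu),1\rangle,\qquad \widetilde f(\mu)=\int_\R f(\cdot,y)e^{-\mu y}\,dy.
\end{equation}

\begin{thm}\label{thm:NLS}
Let $\sigma=\pm1$, $u_0\in L^2(\T)$ and $t\in\R$. Let $u$ solve \eqref{eq:NLS}, and set $v=e^{2i\sigma t\|u_0\|^2}u(t)$. The operator
\[
\cA_t=e^{-it(2L^{\rm NLS}_{u_0}+1)}\,\Sigma
\]
is bounded from $\cH^r_-$ to $\cH^r_+$, and the following statements hold.
\begin{itemize}
\item[(i)] For every $x_0\in\T$, the operator $I-e^{ix_0}\cA_t:\cH_-^{-1}\to\cH_-^{-1}+\cH_+^{-1}$ is injective, and its range contains $u_0$. Moreover
\begin{equation}\label{eq:formula}
v(x_0)=\cJ\Big[\big(I-e^{ix_0}\cA_t\big)^{-1}u_0\Big],
\end{equation}
where the limit \eqref{eq:J} exists in $L^1(\T,dx_0)$. If $u_0\in H^1(\T)$, this limit is uniform in $x_0$ and equals the jump \eqref{eq:jump}.
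\item[(ii)] For every $(b_k)\in\ell^1(\Z;\cH^0_-+\cH^0_+)$, the recursion
\begin{equation}\label{eq:rec}
f_k=\cA_tf_{k-1}+b_k,\qquad k\in\Z,
\end{equation}
has a unique solution in $\ell^\infty(\Z;\cH_-^0)$, and the solution operator is bounded. For $b_k=\one_{k=0}\,u_0$, we have $\widehat v(k)=\cJ[f_k]$ for all $k\in\Z$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:KdV}
Let $u_0\in H^2(\T)$ be real-valued with mean zero, and let $u$ solve \eqref{eq:KdV}. For every $t\in\R$, all the conclusions of Theorem~\ref{thm:NLS} hold with $v=u(t)$ and
\[
\cA_t=e^{it(3L^2+3L+1)}\,\Sigma,\qquad L=L^{\rm KdV}_{u_0}.
\]
\end{thm}

As in \eqref{eq:CS}, the initial data enters $\cA_t$ only as a multiplication operator, and time enters only through the exponential of a time-independent operator.

\begin{rem}[A two-sided Neumann series]
There is one structural difference with \eqref{eq:CS}. The operator $\cA_t$ is not a contraction: we will see that it is conjugate to multiplication by $e^{-iZ}$, which contracts for $y<0$ and expands for $y>0$. The inverse in \eqref{eq:formula} is therefore unbounded, and part (ii) takes the place of the Neumann series. It splits $u_0$ uniquely into a part with bounded forward orbit and a part with bounded backward orbit. These two orbits give the non-negative and the negative Fourier coefficients of the solution.
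\end{rem}

There is also a formula on the line, with the same shape as those of \cite{G,KLV}. Here $\cC=(D+\partial_y)^{-1}$ is the convolution with $i/(2\pi Z)$ on $\R^2$, that is, the multiplier $(D+i\eta)^{-1}$ on the Fourier transform $\widetilde f(i\eta)$ in $y$. Let $\mathcal X$ be the space of distributions $f$ such that $\eta\mapsto\widetilde f(i\eta)$ belongs to $L^\infty(\R;L^2(\R))$. We set
\[
\cJ_\R[f]=\int_\R\Big(\lim_{\eta\to+\infty}-i\eta\,\widetilde f(i\eta)\Big)\,dx,
\]
where the limit is taken in $\mathcal S'(\R)$ and the integral is an improper one.

\begin{thm}\label{thm:line}
Let $\sigma=\pm1$, $u_0\in L^2(\R)$ and $t\neq0$. For every $x_0\in\R$, the equation $(Z+2tL^{\rm NLS}_{u_0}-x_0)f=u_0$ has a unique solution in $\mathcal X$. For almost every $x_0$, the solution of \eqref{eq:NLS} on $\R$ is
\[
u(t,x_0)=\frac1{2\pi i}\,\cJ_\R\Big[\big(Z+2tL^{\rm NLS}_{u_0}-x_0\big)^{-1}u_0\Big].
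\]
\end{thm}

Finally, the periodic formula can be evaluated by finite-dimensional linear algebra. In Section~\ref{sec:scheme} we define an approximation $u_K(t)$ with frequencies $|k|\leq K$. It is computed from $\mathcal O(\log^3K)$ matrix exponentials and one linear least-squares problem, whose sizes do not depend on $t$.

\begin{thm}\label{thm:scheme}
Let $\sigma=\pm1$, $s>3$ and $u_0\in H^s(\T)$. Let $u$ solve \eqref{eq:NLS}, and let $u_K$ be given by \eqref{eq:scheme}. For all $t\in\R$ and $K\geq2$,
\[
\|u(t)-u_K(t)\|\leq C_0e^{C_0|t|}K^{-s+3},
\]
where $C_0$ depends only on $s$ and $\sup_{|t'|\leq|t|}\|u(t')\|_{H^s}$.
\end{thm}

This error constant grows exponentially in $t$, whereas that of \cite{ACD} grows linearly. We return to this limitation in Section~\ref{sec:comparison}.

\subsection{Outline}
Section~\ref{sec:norms} collects facts on the Laplace transform in $y$. Section~\ref{sec:formulas} contains the Lax pairs and the proofs of Theorems~\ref{thm:NLS}, \ref{thm:KdV} and~\ref{thm:line}. The scheme is built in Section~\ref{sec:scheme}, and Theorem~\ref{thm:scheme} is proved in Section~\ref{sec:proof}. A standard quadrature estimate is recalled in Section~\ref{sec:appendix}.

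\section{Norms, spaces and Laplace transforms}\label{sec:norms}

The map $f\mapsto\widetilde f$ identifies $\cH^r_\pm$ with the space of $L^2(\T)$-valued functions on the line $\Re\mu=\pm\frac12$ which are square integrable for the measure $|\mu|^{2r}|d\mu|$. Let $S$ be the unitary operator of multiplication by $e^{ix}$ on $L^2(\T)$, and let
\[
R_\mu=(D+\mu)^{-1},\qquad M_\mu=D(D+\mu)^{-1}.
\]
Expanding the kernel of $\cC$ in a geometric series, we see that $\cC$ acts on the $n$-th Fourier mode by convolution in $y$, with $e^{-ny}\one_{y>0}$ if $n\geq0$ and with $-e^{-ny}\one_{y<0}$ if $n<0$. Hence
\begin{equation}\label{eq:laplace}
\widetilde{\cC f}(\mu)=R_\mu\widetilde f(\mu),\qquad \widetilde{\Sigma f}(\mu)=S^{-1}\widetilde f(\mu-1),\qquad \Re\mu=\tfrac12.
\end{equation}

The operator $M_\mu$ vanishes on constants, so it has {\it no pole at $\mu=0$}, and $M_0f=f-\langle f,1\rangle$. We use it on the region
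\[
\Omega=\{\sin w:\ |\Re w|<5\pi/12\},
\]
which lies between the two branches of a hyperbola with foci $\pm1$ and contains the strip $|\Re\mu|\leq\frac34$. For $\mu\in\Omega$ and every integer $n\neq0$, we have $|n+\mu|\geq c(|n|+|\mu|)$. Therefore $M_\mu$ is holomorphic on $\Omega$, and with $\langle\mu\rangle=1+|\mu|$,
\begin{equation}\label{eq:M}
\|M_\mu f\|=\|M_\mu^*f\|\leq C\min\big(\|f\|,\langle\mu\rangle^{-1}\|Df\|\big).
\end{equation}

We also need the periodic kernel
\[
G_\mu(\theta)=\sum_{k\in\Z}\frac{e^{ik\theta}}{k-\mu}=\frac{2\pi i\,e^{i\mu\theta}}{1-e^{2\pi i\mu}},\qquad 0<\theta<2\pi.
\]
For $\mu=\pm\frac12+i\eta$ its modulus is $2\pi e^{-\eta\theta}/(1+e^{-2\pi\eta})$, so that
\begin{equation}\label{eq:G}
\|G_\mu\|_{L^\infty}\leq2\pi,\qquad\|G_\mu\|_{L^2}\leq C|\mu|^{-1/2},\qquad\|G_\mu\|_{L^1}\leq C|\mu|^{-1}.
\end{equation}
Since $R_\mu$ is the convolution with $G_{-\mu}$, it maps $L^1$ to $L^\infty$ with norm at most $2\pi$ when $\Re\mu=\frac12$.

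\begin{lem}\label{lem:mult}
Let $U:\Omega\to\mathcal L(L^2(\T))$ be bounded and holomorphic, and let $\mathbf U$ act on each of $\cH^r_-$ and $\cH^r_+$ by $\widetilde f(\mu)\mapsto U(\mu)\widetilde f(\mu)$. The two definitions agree on $\cH^r_-\cap\cH^r_+$, so $\mathbf U$ is a bounded operator on $\cH^r_-+\cH^r_+$. If $f\in L^2(\T)$ does not depend on $y$, then $\mathbf Uf=U(0)f$.
\end{lem}

\begin{proof}
By the Paley--Wiener theorem, the Laplace transform identifies $\cH^0_-\cap\cH^0_+$ with the Hardy space of the strip $|\Re\mu|<\frac12$. Multiplication by $U$ preserves this space, which proves the first claim for $r=0$. The case $r=-1$ follows, because $2+\partial_y$ maps $\cH^0_\pm$ onto $\cH^{-1}_\pm$, commutes with $\mathbf U$, and is injective on $\cH^0_-+\cH^0_+$.

Let $f$ be independent of $y$. The functions $\one_{y<0}f\in\cH^0_-$ and $\one_{y>0}f\in\cH^0_+$ have transforms $-f/\mu$ and $f/\mu$. The function $(U(\mu)-U(0))f/\mu$ is in the Hardy space of the strip, so it is the transform of some $g\in\cH^0_-\cap\cH^0_+$. Then
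\[
\mathbf Uf=\big(\one_{y<0}U(0)f-g\big)+\big(\one_{y>0}U(0)f+g\big)=U(0)f.\qedhere
\]
\end{proof}

\section{Explicit formulas}\label{sec:formulas}

\subsection{From a difference equation to the formula}

In both periodic theorems, the exponential in $\cA_t$ acts on $\widetilde f(\mu)$ as an operator $E(\mu)$ on $L^2(\T)$. We check below that $E(\mu)$ is uniformly bounded on $\Re\mu=\frac12$, so that $\cA_t$ is bounded. The rest follows from the next proposition.

\begin{prop}\label{prop:abstract}
Let $U:\Omega\to\mathcal L(L^2(\T))$ be holomorphic, with $U$ and $U^{-1}$ uniformly bounded. Assume that
\begin{align}
S^{-1}U(\mu-1)S&=U(\mu)E(\mu)\quad\text{for }\Re\mu=\tfrac12,\label{eq:diff}\\
U(0)u_0&=v,\label{eq:zero}\\
\|U(\mu)^*1-1\|&\to0\quad\text{as }|\mu|\to\infty.\label{eq:infty}
\end{align}
Then (i), with the limit in $L^1$, and (ii) of Theorem~\ref{thm:NLS} hold. If in addition $v\in H^1$ and the norm in \eqref{eq:infty} is $\mathcal O(|\mu|^{-1})$, then the limit in (i) is uniform and equals \eqref{eq:jump}.
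\end{prop}

\begin{proof}
By Lemma~\ref{lem:mult}, applied to $U$ and $U^{-1}$, the operator $\mathbf U$ is an automorphism of $\cH^r_-$, of $\cH^r_+$ and of their sum. By \eqref{eq:laplace}, \eqref{eq:diff} and \eqref{eq:zero},
\begin{equation}\label{eq:conj}
\mathbf U\cA_t=\Sigma\mathbf U\ \text{ on }\cH^r_-,\qquad \mathbf Uu_0=v.
\end{equation}
Set $\phi_\mu=(U(\mu)^*)^{-1}1$. Then $\|\phi_\mu-1\|\leq C\|U(\mu)^*1-1\|\to0$, and for $g=\mathbf Uf$,
\begin{equation}\label{eq:pair}
\langle\widetilde f(\mu),1\rangle=\langle\widetilde g(\mu),\phi_\mu\rangle.
\end{equation}

We begin with (ii). By \eqref{eq:conj}, the recursion is equivalent to $g_k=e^{-iZ}g_{k-1}+\mathbf Ub_k$, where $g_k=\mathbf Uf_k$. A solution of the homogeneous recursion satisfies $|g_k|=e^{ky}|g_0|$, so it is bounded in $\cH^0_-$ only if $g_0=0$. Next, let
\[
\chi_k=e^{-ikZ}\one_{y<0}\ \text{ for }k\geq0,\qquad\chi_k=-e^{-ikZ}\one_{y>0}\ \text{ for }k<0.
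\]
Then $\chi_k-e^{-iZ}\chi_{k-1}=\one_{k=0}$ and $|\chi_k|\leq\min(1,e^{-y})$. Multiplication by $\chi_k$ is thus bounded from $\cH^0_-+\cH^0_+$ to $\cH^0_-$, uniformly in $k$, and $g_k=\sum_j\chi_{k-j}\mathbf Ub_j$ is the bounded solution. For $b_k=\one_{k=0}u_0$ we get $g_k=\chi_kv$, whose transform is $e^{-ikx}v/(k-\mu)$. By \eqref{eq:pair},
\[
-\mu\langle\widetilde{f_k}(\mu),1\rangle=\frac{\mu}{\mu-k}\langle e^{-ikx}v,\phi_\mu\rangle\longrightarrow\widehat v(k).
\]

We turn to (i). For $f\in\cH^{-1}_-$ and $g=\mathbf Uf$, the equation $(I-e^{ix_0}\cA_t)f=u_0$ is equivalent to
\begin{equation}\label{eq:free}
(1-e^{i(x_0-Z)})\,g=v.
\end{equation}
A solution of the homogeneous equation is supported at the point $(x_0,0)$. Pairing it with a test function of $y$ gives an element of $L^2(\T)$ supported at one point, so it vanishes. This proves injectivity. If $v$ is bounded, the function $v/(1-e^{i(x_0-Z)})=\sum_ke^{ikx_0}\chi_kv$ solves \eqref{eq:free}, and its transform is
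\begin{equation}\label{eq:gtilde}
\widetilde g(\mu)(x)=v(x)\,G_\mu(x_0-x).
\end{equation}
By \eqref{eq:G}, this formula defines a bounded map $v\mapsto g$ from $L^2(\T)$ to $\cH^{-1}_-$. By density, it solves \eqref{eq:free} for every $v\in L^2(\T)$.

By \eqref{eq:pair} and \eqref{eq:gtilde}, the function $x_0\mapsto-\mu\langle\widetilde f(\mu),1\rangle$ is the convolution of $v\overline{\phi_\mu}$ with $-\mu G_\mu$. The first factor tends to $v$ in $L^1$. The second is bounded in $L^1$, and each of its Fourier coefficients $\mu/(\mu-k)$ tends to $1$. Hence the convolution tends to $v$ in $L^1$, which is \eqref{eq:formula}.

Under the additional assumptions, uniformly in $x_0$,
\[
|\langle\widetilde f(\mu)-\widetilde g(\mu),1\rangle|\leq\|v\|_{L^\infty}\|G_\mu\|\,\|\phi_\mu-1\|\leq C|\mu|^{-3/2}.
\]
So $\langle f-g,1\rangle$ is continuous in $y$, and $f-g$ contributes neither to \eqref{eq:jump} nor to \eqref{eq:J}. Finally, $\langle g(\cdot,y),1\rangle$ equals $\sum_{k\geq0}\widehat v(k)e^{ikx_0+ky}$ for $y<0$, and $-\sum_{k<0}\widehat v(k)e^{ikx_0+ky}$ for $y>0$. Since $\widehat v\in\ell^1$, both definitions of $\cJ[g]$ give $v(x_0)$, uniformly in $x_0$.
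\end{proof}

It remains to construct $U$. In the computations below, functions are identified with multiplication operators, and $(Du)$ in parentheses means multiplication by the function $Du$. We write $D_\mu=D+\mu$, and we take $t>0$ to fix the notation. We will use the identities
\begin{equation}\label{eq:rules}
M_\mu=I-\mu R_\mu,\qquad S^{-1}DS=D+1,\qquad S^{-1}M_{\mu-1}S=M_\mu+R_\mu.
\end{equation}

\subsection{The cubic Schr\"odinger equation on the torus}\label{sec:NLS}

Our Lax pair is
\[
L_u(\mu)=D+\sigma uR_\mu\bar u,\qquad P_u(\mu)=D^2+2\sigma uM_\mu\bar u.
\]
The operator $P_u$ is defined for all $\mu\in\Omega$, while $L_u$ is needed only on $\Re\mu=\frac12$. On that line, $\|uR_\mu\bar u\|\leq2\pi\|u\|^2$. Thus $E(\mu)=e^{-it(2L_{u_0}(\mu)+1)}$ has norm at most $e^{4\pi t\|u_0\|^2}$, and it depends continuously on $u_0\in L^2$.

\begin{lem}\label{lem:LaxNLS}
Let $u$ be a smooth solution of \eqref{eq:NLS} and $v(t)=e^{2i\sigma t\|u_0\|^2}u(t)$. For $\Re\mu=\frac12$,
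\[
i\partial_tL_u(\mu)=[P_u(\mu),L_u(\mu)],\qquad S^{-1}P_u(\mu-1)S=P_u(\mu)+2L_u(\mu)+1.
\]
Moreover $i\partial_tv=P_u(0)v$.
\end{lem}

\begin{proof}
Let $\Lambda=L_u(\mu)+\mu=D_\mu+\sigma uR_\mu\bar u$ and $B=D_\mu^2+2\sigma|u|^2$. By \eqref{eq:rules},
\[
P_u(\mu)=B-2\mu\Lambda+\mu^2,
\]
so $[P_u,L_u]=[B,\Lambda]$. The Leibniz rule and \eqref{eq:NLS} give the operator identities
\[
Bu=uD_\mu^2+2(Du)D_\mu+i(\partial_tu),\qquad \bar uB=D_\mu^2\bar u-2D_\mu(D\bar u)-i(\partial_t\bar u).
\]
Hence $[B,uR_\mu\bar u]=2(D|u|^2)+i\partial_t(uR_\mu\bar u)$. Since $[B,D_\mu]=-2\sigma(D|u|^2)$, we obtain $[B,\Lambda]=i\partial_t\Lambda$.

The second identity follows directly from \eqref{eq:rules}. For the third, $uM_0(\bar uv)=(|u|^2-\|u\|^2)v$, and $\|u\|$ is conserved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NLS}]
For $\mu\in\Omega$, we define $U(t,\mu)$ by
\begin{equation}\label{eq:U}
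i\partial_tU=P_{u(t)}(\mu)\,U,\qquad U_{|t=0}=I.
\end{equation}
We use two facts from \cite{Bou}. First, the solution map of \eqref{eq:NLS} is continuous from $L^2(\T)$ to $C([0,t];L^2)\cap L^4([0,t]\times\T)$, and it preserves smoothness. Second, on a time interval of length at most one containing $t_0$,
\[
\|f\|_{L^\infty_tL^2_x}+\|f\|_{L^4_{t,x}}\leq C\big(\|f(t_0)\|+\|(i\partial_t-D^2)f\|_{L^{4/3}_{t,x}}\big).
\]
By \eqref{eq:M} and H\"older's inequality,
\[
\|uM_\mu(\bar uf)\|_{L^{4/3}_{t,x}}\leq C\|u\|_{L^4_{t,x}}^2\|f\|_{L^4_{t,x}}.
\]
Divide $[0,t]$ into finitely many intervals on which $\|u\|_{L^4_{t,x}}$ is small. On each of them, the Duhamel series for \eqref{eq:U} converges, forward and backward in time, uniformly in $\mu\in\Omega$. Therefore $U(\mu)=U(t,\mu)$ and its inverse are bounded and holomorphic on $\Omega$. They depend continuously on $u_0\in L^2$ in operator norm, and $\|U(\cdot,\mu)f\|_{L^4_{t,x}}\leq C\|f\|$.

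Suppose first that $u_0$ is smooth, so that all our propagators preserve $C^\infty(\T)$. Let $\Re\mu=\frac12$. The Lax equation gives $L_{u(t)}(\mu)U(t,\mu)=U(t,\mu)L_{u_0}(\mu)$. Hence $W=U(t,\mu)e^{-it(2L_{u_0}(\mu)+1)}$ solves
\[
i\partial_tW=\big(P_{u(t)}(\mu)+2L_{u(t)}(\mu)+1\big)W,\qquad W_{|t=0}=I.
\]
By Lemma~\ref{lem:LaxNLS}, so does $S^{-1}U(t,\mu-1)S$, and \eqref{eq:diff} follows by uniqueness. The last identity of the lemma gives \eqref{eq:zero}. Both extend to $u_0\in L^2$ by continuity.

Finally, for $f\in L^2(\T)$,
\[
|\langle U(t,\mu)f-f,1\rangle|=2\Big|\int_0^t\langle\bar u\,U(t',\mu)f,M_\mu^*\bar u\rangle\,dt'\Big|\leq C\|f\|\,\|M_\mu^*\bar u\|_{L^2_{t,x}}.
\]
The last norm tends to $0$ as $|\mu|\to\infty$, by dominated convergence. If $u_0\in H^1$, it is $\mathcal O(|\mu|^{-1})$ by \eqref{eq:M}. This proves \eqref{eq:infty}, and Proposition~\ref{prop:abstract} applies.
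\end{proof}

\subsection{The Korteweg--de\,Vries equation}

Let $w$ be the function of mean zero such that $(Dw)=u$, and let $p=(Du)+uw$. The Lax pair is now
\[
L_u(\mu)=D+uR_\mu,\qquad P_u(\mu)=D^3+3uDM_\mu+3pM_\mu-3uM_\mu w.
\]
Since $[D_\mu,w]=u$, we have $R_\mu uR_\mu=wR_\mu-R_\mu w$, and so
\begin{equation}\label{eq:L2}
L_u(\mu)^2=D^2+2uM_\mu+pR_\mu-uR_\mu w.
\end{equation}
For $u_0\in H^2$ and $\Re\mu=\frac12$, the operator $3L_{u_0}^2+3L_{u_0}+1$ is thus a uniformly bounded perturbation of $3D^2+3D+1$. It follows that $E(\mu)=e^{it(3L_{u_0}(\mu)^2+3L_{u_0}(\mu)+1)}$ is uniformly bounded and depends continuously on $u_0\in H^2$.

\begin{lem}\label{lem:LaxKdV}
Let $u$ be a smooth solution of \eqref{eq:KdV} with mean zero. For $\Re\mu=\frac12$,
\[
\partial_tL_u(\mu)=i[P_u(\mu),L_u(\mu)],\qquad S^{-1}P_u(\mu-1)S=P_u(\mu)+3L_u(\mu)^2+3L_u(\mu)+1.
\]
Moreover $\partial_tu=iP_u(0)u$.
\end{lem}

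\begin{proof}
The equation reads $\partial_tu=i(D^3u+6uDu)$. Let $\Lambda=D_\mu+uR_\mu$ and $B=D_\mu^3+3D_\mu u$. Using $\Lambda^2=D_\mu^2+2u+pR_\mu-uR_\mu w$ and $DM_\mu=D_\mu-2\mu+\mu^2R_\mu$, we find
\[
P_u(\mu)=B-3\mu\Lambda^2+3\mu^2\Lambda-\mu^3.
\]
Therefore
\[
[P_u,L_u]=[B,\Lambda]=-3D_\mu(Du)+[D_\mu^3,u]R_\mu+3(Du^2)R_\mu=(D^3u+6uDu)R_\mu,
\]
where we used $[D_\mu^3,u]=3(Du)D_\mu^2+3(D^2u)D_\mu+(D^3u)$. This is the first identity. By \eqref{eq:rules},
\[
S^{-1}P_u(\mu-1)S-P_u(\mu)=3D^2+3D+1+6uM_\mu+3uR_\mu+3pR_\mu-3uR_\mu w,
\]
and \eqref{eq:L2} gives the second identity. Finally, the functions $u$ and $wu=\frac12(Dw^2)$ have mean zero, so $M_0$ fixes them. Hence
\[
P_u(0)u=D^3u+3uDu+3pu-3wu^2=D^3u+6uDu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KdV}]
We want to solve $\partial_tU=iP_{u(t)}(\mu)U$ for $\mu\in\Omega$. The term $3uDM_\mu$ is of order one, and we remove it by a change of unknown. Let
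\[
Q=\one_{|D|>n_0},\qquad\Gamma(t)=I-w(t)R_\mu Q.
\]
The operator $R_\mu Q$ is holomorphic on $\Omega$ and uniformly bounded from $L^2$ to $H^1$. We fix $n_0$ so large that $\|wR_\mu Q\|\leq\frac12$ on $[0,t]\times\Omega$. Since $[D^3,w]=3uD^2+3(Du)D+(D^2u)$,
\begin{align*}
P_u\Gamma-\Gamma D^3={}&3uDM_\mu(I-Q)-3(Du)M_\mu Q-(D^2u)R_\mu Q\\
&-3uM_\mu(wM_\mu+uR_\mu)Q+3(pM_\mu-uM_\mu w)\Gamma.
\end{align*}
We also have $\partial_t\Gamma=-i(D^2u+3u^2-3\|u\|^2)R_\mu Q$. All these terms are bounded on $L^2$ uniformly in $\mu\in\Omega$, holomorphic in $\mu$, and continuous with respect to $u\in H^2$. We may thus define $U(t,\mu)=\Gamma(t)Y(t)\Gamma(0)^{-1}$, where
\[
\partial_tY=iD^3Y+\Gamma^{-1}\big(i(P_u\Gamma-\Gamma D^3)-\partial_t\Gamma\big)Y,\qquad Y_{|t=0}=I.
\]
By the Duhamel series, $U$ and $U^{-1}$ are bounded and holomorphic on $\Omega$, and they depend continuously on $u_0\in H^2$.

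For smooth $u_0$, the same operators are bounded on every Sobolev space of positive order, and $U$ is the propagator of $iP_u$ on $C^\infty(\T)$. Lemma~\ref{lem:LaxKdV} then yields \eqref{eq:diff} and \eqref{eq:zero}, exactly as in Section~\ref{sec:NLS}. Moreover,
\[
\langle U(t,\mu)f-f,1\rangle=i\int_0^t\langle U(t',\mu)f,P_u(\mu)^*1\rangle\,dt',
\]
where $P_u(\mu)^*1=3M_\mu^*(Du+\bar p)-3\bar wM_\mu^*u$. By \eqref{eq:M}, this gives $\|U(t,\mu)^*1-1\|\leq C\langle\mu\rangle^{-1}$, with $C$ depending only on $t$ and $\|u\|_{L^\infty([0,t];H^2)}$. These three properties extend to $u_0\in H^2$ by continuity, and Proposition~\ref{prop:abstract} applies.
\end{proof}

\subsection{The cubic Schr\"odinger equation on the line}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
We define $L_u(\mu)$, $P_u(\mu)$ and $U(\mu)=U(t,\mu)$ as in Section~\ref{sec:NLS}, now on $L^2(\R)$ and for $\mu\notin\R$. The kernel of $R_\mu$ is bounded by $1$, and $\|M_\mu\|\leq|\mu|/|\Im\mu|$. The two facts quoted after \eqref{eq:U} also hold on $\R$, by the Strichartz estimates and \cite{Ts}. Hence $U$ is holomorphic off the real axis, and $U(i\eta)^{\pm1}$ is uniformly bounded.

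As $\eta\to0$, $M_{i\eta}$ and its adjoint tend strongly to $I$. By the Duhamel series, $U(i\eta)^{\pm1}$ and their adjoints converge strongly. The limit $U(0)$ is the propagator of $D^2+2\sigma|u|^2$, so that $U(0)u_0=u(t)$.

Replacing $S$ by $e^{i\xi x}$ in the proof of \eqref{eq:diff}, we obtain for all $\xi\in\R$
\[
e^{-i\xi x}U(\mu-\xi)=U(\mu)\,e^{-it(2\xi L_{u_0}(\mu)+\xi^2)}e^{-i\xi x}.
\]
We apply this to a Schwartz function and differentiate at $\xi=0$. For $U=U(i\eta)$ and $\eta\neq0$, it shows that $U$ maps $\mathcal S(\R)$ into the domain of $x$, and that on $\mathcal S(\R)$
\begin{equation}\label{eq:comm}
U\,\big(x+2tL_{u_0}(i\eta)\big)=\big(x-(\partial_\eta U)U^{-1}\big)\,U.
\end{equation}
The operators in parentheses are bounded perturbations of the self-adjoint operators $x+2tD$ and $x$, and $\mathcal S(\R)$ is a core for the first. They have a common resolvent point, so $U$ maps one domain onto the other and \eqref{eq:comm} holds on the full domain.

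The Fourier transform in $y$ turns $Z$ into $x-\partial_\eta$, and the right-hand side $u_0$ into $2\pi\delta(\eta)u_0$. For $f\in\mathcal X$, the equation $(Z+2tL_{u_0}-x_0)f=u_0$ therefore means that
\[
\partial_\eta\widetilde f=\big(x-x_0+2tL_{u_0}(i\eta)\big)\widetilde f
\]
weakly on each half-line $\pm\eta>0$, and that the weak limits at $0$ satisfy $\widetilde f(0^+)-\widetilde f(0^-)=-2\pi u_0$. By \eqref{eq:comm}, the equivalent problem for $\widetilde g=U\widetilde f$ is
\[
\partial_\eta\widetilde g=(x-x_0)\widetilde g\ \text{ for }\eta\neq0,\qquad\widetilde g(0^+)-\widetilde g(0^-)=-2\pi u(t).
\]
Its only solution bounded in $L^2(\R)$ is
\[
\widetilde g(i\eta)=-2\pi\,{\rm sgn}(\eta)\,u(t)\,e^{\eta(x-x_0)}\one_{\eta(x-x_0)<0}.
\]
This proves existence and uniqueness.

Let $x_0$ be a Lebesgue point of $u(t)$ and of $|u(t)|^2$. As $\eta\to+\infty$, we have $\|\widetilde g(i\eta)\|_{L^2}=\mathcal O(\eta^{-1/2})$ and $-i\eta\,\widetilde g(i\eta)\to2\pi i\,u(t,x_0)\delta_{x_0}$ in $\mathcal S'$. Let $\phi\in\mathcal S(\R)$ and $\phi(t')=e^{-it'D^2}\phi$. As in the proof of \eqref{eq:infty},
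\[
\|(U^*)^{-1}\phi-\phi(t)\|_{L^2}\leq C\|M_{i\eta}^*(\bar u\,\phi(\cdot))\|_{L^2_{t,x}}.
\]
By the Strichartz estimates, $|u|^2u\in L^1_tL^2_x$ on $[0,t]$. The local smoothing effect \cite{CS} then gives $\bar u\,\phi(\cdot)\in L^2_tH^{1/2}_x$. Since $\eta\xi^2/(\xi^2+\eta^2)\leq|\xi|$, dominated convergence shows that the right-hand side above is $o(\eta^{-1/2})$. From $\langle\widetilde f,\phi\rangle=\langle\widetilde g,(U^*)^{-1}\phi\rangle$ we conclude that
\[
-i\eta\,\widetilde f(i\eta)\longrightarrow2\pi i\,u(t,x_0)\,e^{itD^2}\delta_{x_0}\quad\text{in }\mathcal S'(\R).
\]
The Fresnel kernel $e^{itD^2}\delta_{x_0}$ has improper integral $1$, which gives the formula.
\end{proof}

\section{A scheme based on the explicit formula}\label{sec:scheme}

\subsection{Construction of the scheme}

We return to \eqref{eq:NLS} on $\T$ and identify operators with their matrices in the Fourier basis. Let $\mathbf e_n$ be the row vector which extracts the $n$-th Fourier coefficient, and let $|\cdot|$ be the $\ell^2$ norm. By \eqref{eq:diff} and \eqref{eq:zero}, the rows $U_n=\mathbf e_nU$ satisfy
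\begin{equation}\label{eq:rows}
U_{n+1}(\mu-1)S=U_n(\mu)E(\mu),\qquad\widehat v(n)=U_n(0)u_0.
\end{equation}
The first equation is the transpose of the recursion \eqref{eq:rec}. We will see in \eqref{eq:decay} that $U_n(\mu)\to e^{-itn^2}\mathbf e_n$ at infinity. We solve \eqref{eq:rows} approximately by rational functions of $\mu$ with this limit.

Fix $K\geq2$. With indices $|j|,|\ell|\leq2K$, define
\[
\mathbf S=(\one_{j=\ell+1}),\qquad\mathbf D=(j\one_{j=\ell}),\qquad\mathbf T=(\widehat{u_0}(j-\ell)),\qquad\mathbf u_0=(\widehat{u_0}(j)),
\]
and
\[
\mathbf E(\mu)=\exp\Big(-it\big(\mathbf I+2\mathbf D+2\sigma\mathbf T(\mathbf D+\mu)^{-1}\mathbf T^*\big)\Big).
\]
Let $N=\lceil(\log K)^3\rceil$ and $h=N^{-1/2}$. The poles and the collocation nodes are
\[
\mathcal P=\big\{\pm\sin(\tfrac\pi3+iqh):|q|\leq N\big\},\qquad\mu_q=\tfrac12+\tfrac i2\sinh(qh),\quad|q|\leq2N.
\]
For $|n|\leq K$, we look for row vectors of the form
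\[
V_n(\mu)=e^{-itn^2}\mathbf e_n+\sum_{a\in\mathcal P}\frac a{a-\mu}\,\mathbf c_{n,a}.
\]
We call $\mathbf c=(\mathbf c_{n,a})$ {\it admissible} if each $\mathbf c_{n,a}$ is supported in $\{j:|j-n|\leq K/2\}$, and if
\[
\mathbf c_{K,a}=0\ \text{ for }\Re a>0,\qquad\mathbf c_{-K,a}=0\ \text{ for }\Re a<0.
\]
These last two conditions serve as boundary conditions at $n=\pm K$. Among admissible $\mathbf c$, we take the unique minimizer of the quadratic function
\[
\Phi(\mathbf c)=\sum_{n=-K}^{K-1}\sum_{|q|\leq2N}\big|V_{n+1}(\mu_q-1)\mathbf S-V_n(\mu_q)\mathbf E(\mu_q)\big|^2+K^{2-2s}\sum_{n,a}|\mathbf c_{n,a}|^2.
\]
The scheme is
\begin{equation}\label{eq:scheme}
\widehat{u_K}(t,k)=e^{-2i\sigma t|\mathbf u_0|^2}\,V_k(0)\,\mathbf u_0\ \text{ for }|k|\leq K,\qquad\widehat{u_K}(t,k)=0\ \text{ for }|k|>K.
\end{equation}

\subsection{Comparison with other schemes}\label{sec:comparison}

Unlike time-stepping methods such as \cite{LW,FW}, the scheme never computes the solution at intermediate times. Unlike the finite-gap method of \cite{BNT} for \eqref{eq:KdV}, it does not use the spectral curve. After the $4N+1$ exponentials are formed, the normal equations are block tridiagonal, with $2K+1$ blocks of size $\mathcal O(KN)$. They can be solved in $\mathcal O(K^4N^3)$ operations.

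Theorem~\ref{thm:scheme} shows that the formula can be computed with spectral accuracy. We do not claim that this is faster than time stepping, and we have not tested the scheme numerically. We also do not recover the linear growth in $t$ of the error bound in \cite{ACD}. That bound uses the self-adjointness of the Lax operators, which fails for $L_u(\mu)$. In the focusing case, modulational instability leads us to expect exponential growth. In the defocusing case, we do not know whether a variant of the scheme has linear error growth.

\section{Proving convergence}\label{sec:proof}

We set $m=s-1$. In this section, $C$ denotes any constant of the form $C_0e^{C_0|t|}$, with $C_0$ as in Theorem~\ref{thm:scheme}, and $c>0$ denotes an absolute constant. By our choice of $N$, the quantity $e^{-c\sqrt N}$ decays faster than any power of $K$.

\subsection{Prerequisites for the proof}

\subsubsection{Localization in frequency}

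Let $U^\pm(\mu)$ be defined by \eqref{eq:U}, with $M_\mu$ replaced by $M_\mu\one_{\pm D>0}$. This multiplier is holomorphic and satisfies \eqref{eq:M} on the larger region $\Omega^\pm=\Omega\cup\{\pm\Re\mu>0\}$. Hence $U^\pm$ and its inverse are bounded and holomorphic on $\Omega^\pm$.

Let $\Pi_K=\one_{|D|\leq2K}$. Let $E_K(\mu)$ be defined as $E(\mu)$, with $u_0R_\mu\overline{u_0}$ replaced by $\Pi_Ku_0R_\mu\Pi_K\overline{u_0}\,\Pi_K$. It commutes with $\Pi_K$, and its matrix on the range of $\Pi_K$ is $\mathbf E(\mu)$.

\begin{lem}\label{lem:local}
For $\mu\in\Omega$, $n\in\Z$ and $\epsilon\in\{-1,1\}$,
\begin{align}
|U_n(\mu)\one_{|D-n|>K/2}|&\leq CK^{-m},\label{eq:band}\\
\|\one_{\pm D\geq K/2}\,\big(U(\mu)^\epsilon-U^\pm(\mu)^\epsilon\big)\|&\leq CK^{-m},\label{eq:side}\\
\|\Pi_K\big(U(\mu)^\epsilon-e^{-i\epsilon tD^2}\big)\|&\leq CK\langle\mu\rangle^{-1}.\label{eq:decay}
\end{align}
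Estimate \eqref{eq:decay} also holds for $U^\pm$ on $\Omega^\pm$. For $\Re\mu=\frac12$,
\begin{equation}\label{eq:EK}
\|\one_{|D|\leq3K/2}\,\big(E(\mu)-E_K(\mu)\big)\|\leq CK^{-m}.
\end{equation}
\end{lem}

\begin{proof}
For a non-empty set $J\subset\Z$, consider the norm $\|(1+{\rm dist}(D,J))^mf\|$. We call an operator {\it local} if it is bounded by $C$ in all these norms. A local operator $A$ satisfies
\begin{equation}\label{eq:off}
\|\one_{D\in J'}A\one_{D\in J}\|\leq C(1+{\rm dist}(J,J'))^{-m}.
\end{equation}
Bounded Fourier multipliers are local, and unimodular ones are isometries for these norms. Multiplication by $u$ or $\bar u$ is local, because $\sum_k(1+|k|)^m|\widehat u(k)|\leq C\|u\|_{H^s}$. By the Duhamel series, the propagators defining $U$, $U^\pm$, $E$ and $E_K$, between any two times in $[0,t]$, are local. This gives \eqref{eq:band}.

Writing $U^+(t,t')$ for the propagator from time $t'$ to time $t$, we have
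\[
U(t,0)-U^+(t,0)=-2i\sigma\int_0^tU^+(t,t')\,u\,\one_{D<0}M_\mu\bar u\,U(t',0)\,dt'.
\]
Applying \eqref{eq:off} to $U^+(t,t')u$ gives \eqref{eq:side} for the sign $+$, and the sign $-$ is symmetric. Estimate \eqref{eq:decay} follows from Duhamel's formula with the free propagator on the left, since \eqref{eq:M} implies
\[
\|\Pi_KuM_\mu\|=\|M_\mu^*\bar u\,\Pi_K\|\leq CK\langle\mu\rangle^{-1}.
\]
For the inverses, we exchange the times $0$ and $t$.

Lastly, with $\Pi_K^\perp=I-\Pi_K$, the generators of $E$ and $E_K$ differ by a constant multiple of
\[
\Pi_K^\perp u_0R_\mu\overline{u_0}+\Pi_Ku_0R_\mu\Pi_K^\perp\overline{u_0}+\Pi_Ku_0R_\mu\Pi_K\overline{u_0}\,\Pi_K^\perp.
\]
In Duhamel's formula, each term starts with a local operator followed by $\Pi_K^\perp$. So \eqref{eq:EK} follows from \eqref{eq:off}.
\end{proof}

\subsubsection{Rational approximation}

If $a=\pm\sin w$ with $\frac\pi4\leq\Re w\leq\frac{5\pi}{12}$, then $|\Re a|\geq\max(1,|a|)/\sqrt2$. Hence
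\begin{equation}\label{eq:geom}
|a-\mu|\geq c\,(|a|+|\mu|)\qquad\text{for }|\Re\mu|\leq\tfrac12.
\end{equation}

\begin{lem}\label{lem:approx}
The minimum of $\Phi$ is at most $CK^{1-2m}N$.
\end{lem}

\begin{proof}
Let $F_n=\mathbf e_n(U-e^{-itD^2})$ for $|n|<K$, and $F_{\pm K}=\mathbf e_{\pm K}(U^\pm-e^{-itD^2})$. By \eqref{eq:decay}, $|F_n(a)|\leq C\min(1,K/|a|)$ on $\Omega$. For $|\Re\mu|\leq\frac12$, Cauchy's formula expresses $F_n(\mu)$ as the integral of $F_n(a)/(2\pi i(a-\mu))$ over the two curves $a=\pm\sin(\frac\pi3+i\theta)$, $\theta\in\R$.

For $n=K$, the right curve contributes zero, because $F_K$ is holomorphic and $\mathcal O(1/|a|)$ to its right. Likewise, the left curve contributes zero for $n=-K$. By \eqref{eq:geom}, the integrands in the variable $\theta$ are holomorphic for $|\Im\theta|\leq\pi/24$ and bounded there by $CKe^{-|\Re\theta|}$. Lemma~\ref{lem:trap} with $j=1$ gives
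\[
\Big|F_n(\mu)-\sum_{a\in\mathcal P}\frac a{a-\mu}\,\mathbf c'_{n,a}\Big|\leq CKe^{-c\sqrt N},\qquad|\mathbf c'_{n,a}|\leq C,
\]
where $\mathbf c'$ satisfies the boundary conditions at $n=\pm K$.

The coefficients $\mathbf c_{n,a}=\mathbf c'_{n,a}\one_{|D-n|\leq K/2}$ are admissible. By \eqref{eq:band} and \eqref{eq:side}, the corresponding rows satisfy $|V_n(\mu)-U_n(\mu)|\leq CK^{-m}$ for $|\Re\mu|\leq\frac12$. By \eqref{eq:rows} and \eqref{eq:EK}, each of the $\mathcal O(KN)$ terms of $\Phi(\mathbf c)$ is then at most $CK^{-2m}$.
\end{proof}

\subsection{The proof of convergence}

The idea is to multiply the computed rows by $U^{-1}$ and to place them on adjacent strips of the complex plane. This gives a piecewise holomorphic function whose jumps are controlled by the residuals of the scheme. Cauchy's formula then bounds the error.

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
Let $\mathbf c$ be the minimizer. Lemma~\ref{lem:approx} gives $\sum_{n,a}|\mathbf c_{n,a}|^2\leq CKN$. By \eqref{eq:geom} and the Cauchy--Schwarz inequality,
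\begin{equation}\label{eq:Vbound}
\sum_{|n|\leq K}|V_n(\mu)|^2\leq CKN^2\qquad\text{for }|\Re\mu|\leq\tfrac12.
\end{equation}
Let $\rho_n(\mu)=V_{n+1}(\mu-1)S-V_n(\mu)E(\mu)$ be the residual in the exact equation. Lemma~\ref{lem:approx}, \eqref{eq:EK} and \eqref{eq:Vbound} yield $\sum_{n,q}|\rho_n(\mu_q)|^2\leq CK^{1-2m}N^3$. Therefore
\begin{equation}\label{eq:res}
\sum_{n=-K}^{K-1}\sum_{|q|\leq2N}|\rho_n(\mu_q)|\leq CK^{1-m}N^2.
\end{equation}

Define the row vectors
\[
H_n(\mu)=\big(V_n(\mu)-U_n(\mu)\big)U(\mu)^{-1}S^n=V_n(\mu)U(\mu)^{-1}S^n-\mathbf e_0.
\]
By \eqref{eq:zero} and \eqref{eq:diff}, respectively,
\begin{align}
V_k(0)\mathbf u_0-\widehat v(k)&=H_k(0)S^{-k}v,\label{eq:err}\\
H_{n+1}(\mu-1)-H_n(\mu)&=\rho_n(\mu)E(\mu)^{-1}U(\mu)^{-1}S^n\qquad\text{for }\Re\mu=\tfrac12.\label{eq:Hjump}
\end{align}
All poles satisfy $|a|\leq e^{\sqrt N}$. So \eqref{eq:decay} and \eqref{eq:geom} give, for $|\Re\mu|\leq\frac12$,
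\begin{equation}\label{eq:Hbound}
|H_n(\mu)|\leq CKN\min\big(1,e^{\sqrt N}|\mu|^{-1}\big).
\end{equation}

Fix $|k|\leq K$. We integrate $H_n(\mu)/(n-k+\mu)$ over the boundary of the strip $|\Re\mu|<\frac12$ and sum over $|n|\leq K$. Only $n=k$ gives a residue. With all lines oriented upward,
\begin{align}
2\pi i\,H_k(0)={}&\sum_{n=-K}^{K-1}\int_{\Re\mu=\frac12}\frac{H_n(\mu)-H_{n+1}(\mu-1)}{n-k+\mu}\,d\mu\notag\\
&+\int_{\Re\mu=\frac12}\frac{H_K(\mu)}{K-k+\mu}\,d\mu-\int_{\Re\mu=-\frac12}\frac{H_{-K}(\mu)}{-K-k+\mu}\,d\mu.\label{eq:cauchy}
\end{align}

We first bound the sum. Substitute $\mu(\theta)=\frac12+\frac i2\sinh\theta$. For real $\theta$ and every integer $j$, we have $|\mu'(\theta)|=|\mu(\theta)|\leq|j+\mu(\theta)|$. For $|\Im\theta|\leq d$, we have $|\mu(\theta)-\mu(\Re\theta)|\leq d\,|\mu(\Re\theta)|$. If $d$ is a small absolute constant, the points $\mu(\theta)$ and $\mu(\theta)-1$ thus stay in $\Omega$ and still satisfy \eqref{eq:geom} and \eqref{eq:Hbound}, and $\mu'/(j+\mu)$ stays bounded. We can apply Lemma~\ref{lem:trap} with $j=2$ to each integral. By \eqref{eq:Hjump} and \eqref{eq:res}, the sum in \eqref{eq:cauchy} is at most
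\[
Ch\sum_{n,q}|\rho_n(\mu_q)|+CK^2Ne^{-c\sqrt N}\leq CK^{1-m}N^2.
\]

We next bound the boundary terms. Let $H_K^+=V_K(U^+)^{-1}S^K-\mathbf e_0$. Since $V_K$ has no pole in the right half-plane, $H_K^+$ is holomorphic for $\Re\mu>0$. It is $\mathcal O(1/|\mu|)$ there by \eqref{eq:decay}. As $K-k\geq0$, the integral of $H_K^+(\mu)/(K-k+\mu)$ over $\Re\mu=\frac12$ vanishes. The row $V_K$ is supported in $[K/2,3K/2]$, so \eqref{eq:side}, \eqref{eq:decay} and \eqref{eq:Vbound} give, on this line,
\[
|H_K(\mu)-H_K^+(\mu)|\leq CK^{1/2}N\min\big(K^{-m},K|\mu|^{-1}\big).
\]
The first boundary term is therefore at most $CK^{1/2-m}N\log K$. The second is treated in the same way, using $U^-$.

We have shown that $|H_k(0)|\leq CK^{1-m}N^2$ for $|k|\leq K$. By \eqref{eq:err},
\[
\Big(\sum_{|k|\leq K}|V_k(0)\mathbf u_0-\widehat v(k)|^2\Big)^{1/2}\leq CK^{3/2-m}N^2=CK^{5/2-s}N^2\leq CK^{3-s}.
\]
The frequencies $|k|>K$ of $u(t)$ contribute at most $CK^{-s}$. Replacing $\|u_0\|^2$ by $|\mathbf u_0|^2$ in the phase contributes at most $CK^{-2s}$. This completes the proof.
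\end{proof}

\section{Appendix}\label{sec:appendix}

We recall the form of the trapezoidal rule used above. See \cite{TW} for a general account.

\begin{lem}\label{lem:trap}
Let $j\in\{1,2\}$, $N\geq1$ and $h=N^{-1/2}$. Let $F$ be holomorphic near the strip $|\Im\theta|\leq d$, with values in a Hilbert space, and assume that $|F(\theta)|\leq A\min(1,e^{(j-1)\sqrt N-|\Re\theta|})$ on this strip. Then
\[
\Big|\int_\R F(\theta)\,d\theta-h\sum_{|q|\leq jN}F(qh)\Big|\leq C_dAe^{-c_d\sqrt N},
\]
where $C_d,c_d>0$ depend only on $d$.
\end{lem}

\begin{proof}
Moving the line of integration to $\Im\theta=\pm d$ shows that
\[
\Big|\int_\R F(\theta)e^{-i\xi\theta}\,d\theta\Big|\leq2A(1+\sqrt N)e^{-d|\xi|}.
\]
By the Poisson summation formula, $h\sum_{q\in\Z}F(qh)-\int_\R F$ is the sum of these integrals over $\xi\in2\pi\sqrt N\,\Z\setminus\{0\}$. The terms with $|q|>jN$ contribute at most $2Ae^{-\sqrt N}$.
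\end{proof}

\end{document}
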